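# Minimizers of the fractional perimeter in ℝ³ are smooth for every s

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stable $s$-minimal cones, smooth away from the vertex, are half-spaces in $\mathbb R^3$ for every $s\in(0,1)$, and in $\mathbb R^4$ for every $s\in(0,2/3]$. Hence minimizers of the fractional perimeter are smooth in $\mathbb R^3$ for every $s$. For every $s\in(0,1)$ we also obtain the nonlocal Bernstein theorem for graphs over $\mathbb R^3$, and the De Giorgi conjecture for $(-\Delta)^{s/2}u=u-u^3$ in $\mathbb R^4$. For $s\le 2/3$, each statement holds in one more dimension.

## 1. Introduction

Nonlocal minimal surfaces were introduced by Caffarelli, Roquejoffre and Savin [CRS]. Away from $s=1$ they can behave very differently from minimal surfaces. For example, Bucur and Lombardini [BL] show that nonlocal minimal graphs can stick completely to obstacles and to the boundary when $s$ is small. The basic interior questions, regularity and the Bernstein problem, reduce to the classification of cones.

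Call an open cone $E\subset\mathbb R^n$ *regular* if $\Omega=E\cap S^{n-1}$ is a smooth open subset of the sphere with nonempty boundary $M$. Neither $\Omega$ nor $M$ is assumed connected. Let $\nu$ be the outer unit normal of $\Sigma=\partial E\setminus\{0\}$. We call $E$ a *stable $s$-minimal cone* if

$$\mathrm{p.v.}\int_{\mathbb R^n}\frac{\chi_{E^c}(Y)-\chi_E(Y)}{|X-Y|^{n+s}}\,dY=0\qquad(X\in\Sigma)$$

and, for all $\zeta\in C_c^\infty(\Sigma)$,

$$\frac12\iint_{\Sigma\times\Sigma}\frac{(\zeta_X-\zeta_Y)^2}{|X-Y|^{n+s}}\ \ge\ \iint_{\Sigma\times\Sigma}\frac{1-\nu_X\cdot\nu_Y}{|X-Y|^{n+s}}\,\zeta_X^2 .\tag{1}$$

These conditions say that, away from the vertex, the first variation of the $s$-perimeter vanishes and the second variation is nonnegative [DPW, FFMMM]. Regular minimizing cones satisfy them.

### Previous results

- **All $s$.** Savin and Valdinoci [SV1] proved that minimizing cones in $\mathbb R^2$ are flat. This bounds the dimension of the singular set by $n-3$, which has remained the best bound valid for all $s$.
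- **$s$ close to 1.** Minimizing cones are flat for $n\le7$ (Caffarelli and Valdinoci [CV]). Regular stable cones are flat for $n=3$ (Cabré, Cinti and Serra [CCS1]), for $n=4$ (Chan, Dipierro, Serra and Valdinoci [CDSV]), and for $3\le n\le7$ (Dipierro, Serra, Tsiamis and Valdinoci [DSTV]).
- **$s$ close to 0.** Tsiamis [T] proved flatness for $n=3$ by a compactness argument, and left $n=4$ as an open problem.
- **Examples.** The nonlocal Lawson cones of [DPW] are unstable for $3\le n\le6$ [GQWZ]. Singular minimizing cones exist in $\mathbb R^7$ for small $s$ [P], and in $\mathbb R^8$ for all $s$ [dPW] (see [NP] for $s$ close to 1).

Thus the problem in $\mathbb R^3$ was open except near the two endpoints, and the problem in $\mathbb R^4$ was open except near $s=1$.

### New results

**Theorem 1.** *Let $n=3$ and $0<s<1$, or let $n=4$ and $0<s\le 2/3$. Then every regular stable $s$-minimal cone in $\mathbb R^n$ is a half-space.*

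**Corollary 2.** *Let $N=3$ and $0<s<1$, or let $N=4$ and $0<s\le2/3$.*

*(a) If $E$ minimizes the $s$-perimeter in an open subset of $\mathbb R^n$, then $\partial E$ is smooth there when $n\le N$. When $n>N$, it is smooth outside a closed set of Hausdorff dimension at most $n-N-1$.*

*(b) If the subgraph of $u:\mathbb R^N\to\mathbb R$ locally minimizes the $s$-perimeter in $\mathbb R^{N+1}$, then $u$ is affine.*

*(c) Every stable solution $u:\mathbb R^N\to(-1,1)$ of $(-\Delta)^{s/2}u=u-u^3$ is one-dimensional.*

*(d) Every solution $u:\mathbb R^{N+1}\to(-1,1)$ of this equation with $\partial_{N+1}u>0$ is one-dimensional.*

We do not settle $n=4$ with $s>2/3$, or $n=5,6$. These cases remain open when $s$ is not close to 1.

### Method

We use no Simons-type identity and no compactness in $s$. We test stability on the link $M$ with

$$f=(1-\lambda\,\bar\nu\cdot\nu)_+,\qquad \bar\nu=\frac1{|S^{n-2}|}\int_M\nu ,\qquad\lambda\ge1 .$$

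This function vanishes identically exactly when the cone is flat, so nearly flat cones need no separate argument. Since $\bar\nu\cdot\nu$ is a Jacobi field, stability gives a point of $M$ at which the nonlocal curvature is small relative to $f$ (Proposition 4). Calibrations on the sphere, valid for every smooth set, then show that no such point exists.

The reduction to the link by the Hardy profile follows [DPW, CCS1, T], and the kernels below are those of [T]. The calibrations are modelled on the reflection field in Hélein's proof of the isoperimetric inequality [H].

## 2. A pointwise consequence of stability

In this section $n\ge3$ is arbitrary. **All hypersurface and volume measures in $S^{n-1}$ are divided by $|S^{n-2}|$.** Thus an equator has measure 1 and $\bar\nu=\int_M\nu$. Put

$$m=\frac{n+s}2,\qquad \beta=\frac{n-2-s}2>0,\qquad P(\tau,t)=(2\cosh\tau-2t)^{-m}.$$

For $-1\le t<1$ define

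$$A(t)=\int_{\mathbb R}P\,d\tau,\qquad B(t)=\int_{\mathbb R}\cosh(\beta\tau)\,P\,d\tau,\qquad D=B-A .$$

These functions are positive and increasing. Set $d=D(-1)$ and $\widetilde D=D-d\ge0$.

In integrals over $M$, the kernels are evaluated at $t=x\cdot y$. We have $B\le C|x-y|^{1-n-s}$ and $D\le C|x-y|^{3-n-s}$, while $\dim M=n-2$. So $D$ is integrable on $M$, and for Lipschitz $f,g$ the following integrals converge absolutely:

$$c(x)=\int_MB\,(1-\nu_x\cdot\nu_y)\,dy,\qquad 
J(f,g)=\frac12\iint B\,(f_x-f_y)(g_x-g_y)-\int_M c\,fg .$$

If $c(x)=0$ at some point, then $\nu$ is constant. Since $y\cdot\nu_y=0$, the link is then an equator. Hence

$$c>0\text{ everywhere, unless }E\text{ is a half-space.}\tag{2}$$

**Lemma 3.** *Let $E$ be a regular stable $s$-minimal cone. For every Lipschitz function $f$ on $M$ and every $b\in\mathbb R^n$,*

$$J(f,f)+\iint D\,f_xf_y\ge0,\qquad J(b\cdot\nu,f)=0.\tag{3}$$

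*Proof.* By approximation we may take $f$ smooth. Write $X=e^ux$, $Y=e^vy$ and $\tau=v-u$. Up to the normalizing constant,

$$|X-Y|^{-n-s}\,dX\,dY=e^{\beta(u+v)}P(\tau,x\cdot y)\,du\,dv\,dx\,dy.$$

Fix $g\in C_c^\infty(\mathbb R)$ with $\int g^2=1$. Insert $\zeta=e^{-\beta u}L^{-1/2}g(u/L)f(x)$ in (1), symmetrize, and integrate in $u$ for fixed $\tau$. This gives

$$\iint\!\int_{\mathbb R}P\Big[\tfrac12\big(e^{\beta\tau}f_x^2+e^{-\beta\tau}f_y^2\big)\,\nu_x\cdot\nu_y-\gamma(\tau/L)f_xf_y\Big]d\tau\ge0,$$

where $\gamma(r)=\int g(u)g(u+r)\,du$ satisfies $|1-\gamma(r)|\le Cr^2$. Since $\int\tau^2P\,d\tau\le2D/\beta^2$, we may let $L\to\infty$. We obtain

$$\iint\Big[\tfrac12B\,(f_x^2+f_y^2)\,\nu_x\cdot\nu_y-A\,f_xf_y\Big]\ge0,$$

which is the first assertion.

Translation invariance of the equation gives the Jacobi identity

$$\mathrm{p.v.}\int_\Sigma\frac{\nu_X-\nu_Y}{|X-Y|^{n+s}}\,dY=\nu_X\int_\Sigma\frac{1-\nu_X\cdot\nu_Y}{|X-Y|^{n+s}}\,dY$$

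(see [CC], and [T, §2] for cones). Multiply it by $e^{-2\beta u}g_1(u)f(x)$, where $g_1\in C_c^\infty(\mathbb R)$ and $\int g_1=1$. Integrating over $\Sigma$ and symmetrizing, we get

$$\frac12\iint B\,(\nu_x-\nu_y)(f_x-f_y)=\int_M c\,\nu f.$$

This is the second assertion. ∎

**Proposition 4.** *Let $E$ be a regular stable $s$-minimal cone that is not a half-space, and let $\lambda>0$. Then there is a point $x\in M$ with the following property. Setting*

$$\phi(y)=\nu_x\cdot\nu_y,\qquad z=\int_M\phi\,dy,\qquad V=\int_MD\,\phi\,dy,$$

*we have $\lambda z<1$ and*

$$\int_M\big(A+\lambda z\,\widetilde D\big)(1-\phi)\,dy\ \le\ (1-\lambda z)\,V.\tag{4}$$

*Proof.* Let $w=1-\lambda\bar\nu\cdot\nu$, and write $w=f-w_-$ with $f=w_+$.

By (3) with test function 1, we have $\int c\,\nu=0$. Thus $\int cw=\int c>0$ by (2), and so $f\not\equiv0$.

Again by (3), $J(w,f)=J(1,f)=-\int cf$. Since $fw_-=0$ and $B\ge d$,

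$$J(f,f)=J(w,f)+J(w_-,f)=-\int cf-\iint B\,f(x)\,w_-(y)\le-\int cf-d\int f\int w_- .$$

Since $\widetilde D\ge0$ and $f^2=fw$,

$$\iint D\,f_xf_y\le\int f(x)w(x)\Big(\int\widetilde D\,dy\Big)dx+d\Big(\int f\Big)^2 .$$

Adding these inequalities and using (3), we find

$$0\le\int f(x)\Big[-c(x)+w(x)\int\widetilde D\,dy+d\int w\Big]dx .$$

So the bracket is nonnegative at some point $x$ with $w(x)>0$. At this point $z=\bar\nu\cdot\nu_x$ and $w(x)=1-\lambda z$. Moreover,

$$\int w=|M|-\lambda|\bar\nu|^2\le|M|-\lambda z^2=\int(1-\phi)+(1-\lambda z)\int\phi .$$

Writing $\int\widetilde D=\int\widetilde D(1-\phi)+\int\widetilde D\phi$, we conclude that

$$\int\big[B-(1-\lambda z)\widetilde D-d\big](1-\phi)\le(1-\lambda z)\int(\widetilde D+d)\,\phi .$$

This is (4), because $B-\widetilde D-d=A$. ∎

Neither stability nor the equation is used again in the proof of Theorem 1.

## 3. The kernels

From now on $n\in\{3,4\}$, so $0<\beta<1$.

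**Lemma 5.** *On $[-1,1)$ the following hold.*

*(i) $\displaystyle m-\tfrac12\le(1-t)\frac{A'}A\le m-\tfrac12+\frac1{4m}$, and $\displaystyle\frac{D'}D\le \frac{A'}A$.*

*(ii) $\widetilde D\le\eta A$, where $\eta=\frac1{10}$ if $n=3$, and $\eta=\frac3{10}\beta^2$ if $n=4$.*

*(iii) The function $\omega=(n-1)D+tD'$ is positive and increasing.*

*Proof.* (i) Put $\rho=1-t\in(0,2]$ and substitute $2\sinh(\tau/2)=\sqrt{2\rho}\,v$. Then

$$A=(2\rho)^{\frac12-m}\int_{\mathbb R}(1+v^2)^{-m}(1+\rho v^2/2)^{-1/2}\,dv .$$

Hence

$$(1-t)\frac{A'}A=m-\frac12+\frac12\Big\langle\frac{\rho v^2/2}{1+\rho v^2/2}\Big\rangle,$$

where $\langle\cdot\rangle$ is the mean with respect to the last integrand. The fraction lies between $0$ and $v^2/(1+v^2)$, which increases with $|v|$. Removing the decreasing factor $(1+\rho v^2/2)^{-1/2}$ from the weight can only increase the mean of $v^2/(1+v^2)$. Its mean for the weight $(1+v^2)^{-m}$ is $1/(2m)$. This proves the first claim.

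Next, $P_t/P=m/(\cosh\tau-t)$ decreases with $|\tau|$, while $\cosh\beta\tau-1$ increases. Chebyshev's integral inequality gives $D'/D\le A'/A$.

(ii) We have $\cosh\beta\tau-1\le\beta^2(\cosh\tau-1)$ and $(\cosh\tau-1)P_t=-\tanh(\tau/2)P_\tau$. Integration by parts yields

$$D'\le\beta^2\int\frac{P\,d\tau}{2\cosh^2(\tau/2)}\le\frac{\beta^2}2A.$$

By (i) and $m-\frac12\ge\frac{n-1}2$, it follows that

$$\widetilde D(t)\le\frac{\beta^2}2A(t)\int_{-1}^t\Big(\frac{1-t}{1-r}\Big)^{\frac{n-1}2}dr .$$

For $n=3$ the integral equals $\rho\log(2/\rho)\le2/e$, and $\beta^2<1/4$. For $n=4$ it equals $2\rho(1-\sqrt{\rho/2})\le16/27$. Both claims follow.

(iii) Since $D',D''>0$ and $\omega'=nD'+tD''$, only $t<0$ needs attention. There $|t|/(\cosh\tau-t)\le\frac12$. Therefore $|t|D'\le\frac m2D<(n-1)D$ and $|t|D''\le\frac{m+1}2D'<nD'$. ∎

Let $\Lambda$ be the integral of $D(x\cdot y)$ over an equator through $x$, and put

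$$R=\frac{\Lambda}{A(0)},\qquad\theta=\frac{D(0)}{A(0)}.$$

Euler's beta integral gives

$$A(0)=\frac{\Gamma(m/2)^2}{2\Gamma(m)},\qquad B(0)=\frac{\Gamma(\frac{n-1}2)\Gamma(\frac{1+s}2)}{2\Gamma(m)}.$$

Up to normalization, $\Lambda$ is the sharp Hardy constant of $H^{(1+s)/2}(\mathbb R^{n-1})$. Its value is known (see [FS]). With the unnormalized measure $\mathcal H^{n-2}$,

$$|S^{n-2}|\,\Lambda=\int_{S^{n-2}}\int_0^1\frac{r^s(1-r^\beta)^2}{|x-ry|^{n+s}}\,dr\,d\mathcal H^{n-2}(y)=\pi^{\frac{n-1}2}\,\frac{|\Gamma(-\frac{1+s}2)|\,\Gamma(m/2)^2}{\Gamma(m)\,\Gamma(\beta/2)^2}.$$

Consequently

$$R=\frac{2\,\Gamma(\frac{n-1}2)\,\Gamma(\frac{1-s}2)}{(1+s)\,\Gamma(\beta/2)^2},\qquad 1+\theta=\frac{\Gamma(\frac{n-1}2)\,\Gamma(\frac{1+s}2)}{\Gamma(m/2)^2}.\tag{5}$$

**Lemma 6.**

*(i) If $n=3$, then $R\le0.27\,(1-s)$.*

*(ii) If $n=4$ and $\frac14\le s\le\frac23$, then $R<\frac56$ and $\theta\ge\beta^2/4$.*

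*(iii) If $n=4$ and $0<s\le\frac14$, then $\theta\le0.6$, $\;R-\frac12\theta\le0.72$, and $R-\frac32\theta\le0.385$.*

*Proof.* Let $\psi=\Gamma'/\Gamma$. On $(0,\infty)$, $\psi$ is increasing and $\psi'$ is positive and decreasing.

(i) By (5),

$$R=\frac{1-s}{4(1+s)}\cdot\frac{\Gamma(1+\beta)}{\Gamma(1+\beta/2)^2}.$$

The last quotient increases with $\beta$. It is therefore at most $\Gamma(3/2)/\Gamma(5/4)^2=1.078\ldots<1.08$.

(ii) and (iii). Now $R(s)=\sqrt\pi\,\Gamma(\frac{1-s}2)\big/\big[(1+s)\Gamma(\frac{2-s}4)^2\big]$. This function is convex, because

$$(\log R)''=(1+s)^{-2}+\tfrac14\psi'\big(\tfrac{1-s}2\big)-\tfrac18\psi'\big(\tfrac{2-s}4\big)>0.$$

Using $\Gamma(3/8)=2.3704\ldots$ and $\Gamma(7/16)=2.0248\ldots$, we have

$$R(0)=1,\qquad R(\tfrac14)=0.819\ldots,\qquad R(\tfrac23)=\tfrac35\,2^{-1/3}\sqrt3=0.824\ldots$$

So $R\le1-0.7s$ on $[0,\frac14]$, and $R<0.825<\frac56$ on $[\frac14,\frac23]$.

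The product formula for $\Gamma$ and the bound $m<5/2$ give

$$1+\theta=\prod_{j\ge0}\Big(1-\frac{\beta^2}{(m+2j)^2}\Big)^{-1}\ge1+\beta^2\Big(\frac1{m^2}+\frac1{2(m+2)}\Big)\ge1+\frac{\beta^2}4 .$$

The product also shows that $\theta$ decreases with $s$. Thus $\theta\le\theta(0)=\frac\pi2-1<0.6$.

Finally, $\log(1+\theta)$ has second derivative $\frac14\psi'(\frac{1+s}2)-\frac18\psi'(1+\frac s4)>0$. Its first derivative at $s=0$ is $-\log2$. Hence $\theta\ge\frac\pi22^{-s}-1\ge0.57-1.1s$. For $s\le\frac14$ we obtain

$$R-\tfrac12\theta\le0.715,\qquad R-\tfrac32\theta\le0.145+0.95s<0.385 .\qquad∎$$

## 4. Calibrations on the sphere

In this section $\Omega\subset S^{n-1}$ is any smooth open set, and $x$ is any point of $M=\partial\Omega$. Define $\phi,z,V$ as in Proposition 4.

On the sphere put $t(y)=x\cdot y$ and $h(y)=\nu_x\cdot y$. The hemisphere $\Omega_0=\{h<0\}$ is tangent to $\Omega$ at $x$; let $M_0=\partial\Omega_0$. Note that

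$$(\chi_\Omega-\chi_{\Omega_0})\,h=|h|\,\chi_{\Omega\triangle\Omega_0}\ge0 .$$

Define a nonnegative measure $\mu$ on $[-1,1]$ by

$$\int F\,d\mu=\int_{\Omega\triangle\Omega_0}F(t)\,|h|\,dy .$$

For $n=4$, polar coordinates about $x$ give

$$0\le d\mu\le\tfrac12(1-t^2)\,dt,\qquad\int_{M_0}F(t)\,dy=\tfrac12\int_{-1}^1F\,dt.\tag{6}$$

Away from $\pm x$, define the tangent vector fields

$$U=\frac{h\,\nabla t}{1-t^2},\qquad W=\nabla h+tU .$$

We have $|\nabla t|^2=1-t^2$, $|\nabla h|^2=1-h^2$ and $\nabla t\cdot\nabla h=-th$. Also $\Delta t=-(n-1)t$ and $\Delta h=-(n-1)h$. It follows that

$$W\cdot\nabla t=0,\qquad U\cdot W=0,\qquad|U|^2+|W|^2=1,$$

and, for functions $G(t)$ and $a(t)$,

$$\operatorname{div}(GU-aW)=h\Big[G'+(n-2)\frac{a-tG}{1-t^2}\Big].$$

**Lemma 7.** *Let $a,G$ be piecewise smooth on $(-1,1)$ and bounded near $-1$. Assume that $G$ is continuous and that $G=o((1-t)^{-n/2})$ as $t\to1$. Then*

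$$\int_M(GU-aW)\cdot\nu=-\int_{M_0}a+\int\Big[G'+(n-2)\frac{a-tG}{1-t^2}\Big]d\mu,\tag{7}$$

*provided the first two integrals converge absolutely and the bracket has one sign. If, in addition, a function $k(t)$ satisfies*

$$0\le a\le2k,\qquad-(1-t)k\le G\le(1+t)k,\tag{8}$$

*then the left side of (7) is at most $\int_Mk\,(1-\phi)$.*

*Proof.* Remove the caps of radius $r$ about $\pm x$. Apply the divergence theorem in $\Omega$ and in $\Omega_0$, and subtract. Jumps of $a$ contribute nothing, since $W$ is tangent to the level sets of $t$. On $M_0$ we have $U=0$ and $W=\nu_x$.

The boundary term near $-x$ is $O(r^{n-2})$. Near $x$, the hypersurfaces $M$ and $M_0$ are tangent. So $\Omega\triangle\Omega_0$ meets the boundary of the cap in a set of measure $O(r^{n-1})$, on which $|h|=O(r^2)$ and $|U|=O(r)$. This boundary term is therefore $O(r^n|G(\cos r)|)=o(1)$. Letting $r\to0$ proves (7).

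Under (8), the vector

$$k\nabla h+GU-aW=(k-a)W+(G-tk)U$$

has length at most $k$. Take its scalar product with $\nu$ and use $\nabla h\cdot\nu=\phi$. This gives $(GU-aW)\cdot\nu\le k(1-\phi)$. ∎

On $M$ we have $U\cdot\nu=O(|x-y|^2)$ near $x$. Together with the integrability of $D$, this gives the required convergence in each application below.

**Lemma 8.** *We have $|z|\le1$, $\;\int d\mu=\frac{1-z}{n-1}$, and $V\le\Lambda$. If $n=4$ and $s\le\frac23$, then also*

$$V\le\Lambda-\tfrac12D(0)+D(0)\,z .$$

*Proof.* The divergence theorem for $\nabla h$ gives

$$z=-(n-1)\int_\Omega h,\qquad1=-(n-1)\int_{\Omega_0}h .$$

The first two claims follow. Next apply (7) to $D\nabla h$, that is, with $G=-tD$ and $a=-D$. By Lemma 5(iii),

$$V=\Lambda-\int\omega\,d\mu\le\Lambda .$$

Let $n=4$. Since $\omega$ is increasing and $\omega(0)=3D(0)$, (6) gives

$$\int\omega\,d\mu\ge3D(0)\int d\mu+\frac12\int_{-1}^0\big(\omega-3D(0)\big)(1-t^2)\,dt=-D(0)\,z+\int_{-1}^0D\,dt .$$

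Here we used $(1-t^2)\omega=\big(t(1-t^2)D\big)'+2D$.

For $s\le\frac23$ we have $m-\frac12+\frac1{4m}<2$. So Lemma 5(i) gives $D(t)\ge D(0)(1-t)^{-2}$ on $[-1,0]$. Hence $\int_{-1}^0D\ge\frac12D(0)$. ∎

**Lemma 9.** *If $n=3$, then*

$$\int_M\frac{1-\phi}{1-t}\ge\frac38(1-z).$$

*Proof.* Take $k=\frac1{1-t}$, $G=\frac{1+t}{1-t}$ and $a=0$. Then (8) holds. The bracket in (7) equals

$$\frac1{1-t}+\frac1{(1-t)^2}\ge\frac34,$$

and $\int d\mu=\frac12(1-z)$. ∎

**Lemma 10.** *Let $n=4$. Put $k(t)=(1-t)^{-2}$ for $t\le0$ and $k(t)=(1-t)^{-3/2}$ for $t\ge0$. Then*

$$\int_Mk\,(1-\phi)\ge\frac56-\frac54z .$$

*Proof.* Take

$$a=2k\,\chi_{[-1,-1/11]},\qquad G=\frac q{1-t^2},\qquad q(t)=\int_{-1}^t\Big(\frac{15}4(1-r^2)-2a(r)\Big)dr .$$

The bracket in (7) is $(q'+2a)/(1-t^2)=\frac{15}4$. Also $\int_{-1}^1a\,dt=\frac56$. By (6) and Lemma 8, the right side of (7) equals

$$-\frac5{12}+\frac54(1-z)=\frac56-\frac54z .$$

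It remains to check the bounds on $G$ in (8), which read

$$-(1-t)^2(1+t)\,k\le q\le(1+t)^2(1-t)\,k.\tag{9}$$

They also imply the growth conditions on $G$ in Lemma 7.

*The range $-1<t\le-\frac1{11}$.* Here

$$q=\frac{1+t}{1-t}\,Q,\qquad Q=\frac54(1-t^2)(2-t)-2,$$

and (9) becomes $-(1-t)\le Q\le1+t$. The lower bound holds because

$$Q+1-t=(1+t)\Big[\frac54(1-t)(2-t)-1\Big]\ge0 .$$

For the upper bound put $u=-t$. Then

$$4(1+t-Q)=(1-2u)(2-5u)+5u^3 .$$

The product is negative only for $\frac25<u<\frac12$. There it is at least $-\frac1{40}$, while $5u^3>\frac8{25}$.

*The range $-\frac1{11}\le t<1$.* Here $q=\frac56+\frac{15}4t-\frac54t^3>0$, so the lower bound in (9) holds. For $t\le0$,

$$q\le1+3t\le\frac{(1+t)^2}{1-t}.$$

For $t\ge0$, the inequality $(1-t)^{-1/2}\ge1+\frac t2+\frac38t^2$ gives

$$\frac{(1+t)^2}{\sqrt{1-t}}-q\ge\frac16-\frac54t+\frac{19}8t^2 .$$

The right side is positive, since its discriminant is $-\frac1{48}$. ∎

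## 5. Proof of Theorem 1

Suppose that $E$ is not a half-space. In each case we choose $\lambda$, and let $x$ be the point given by Proposition 4. Then $-1\le z<1/\lambda$.

### Dimension three

Take $\lambda=1$. By Lemma 5(i),

$$A(t)\ge\frac{2A(-1)}{1-t},\qquad A(-1)\ge2^{-\frac76-\frac s2}A(0).$$

By Lemma 5(ii), $A+z\widetilde D\ge\frac9{10}A$. Inserting Lemmas 8 and 9 in (4), we get

$$\frac9{10}\cdot\frac34\cdot2^{-\frac76-\frac s2}\,(1-z)\le(1-z)\,R .$$

Since $z<1$, it follows that

$$R\ge0.3\cdot2^{-s/2}\ge0.3\,(1-s).$$

This contradicts Lemma 6(i).

### Dimension four

For $s\le\frac23$, Lemma 5(i) gives $\frac32\le(1-t)A'/A\le2$. Hence $A\ge A(0)k$, with $k$ as in Lemma 10.

We will take $\lambda\le\frac53$, so that $\lambda\eta\le\frac12$. Write $z_-=\max(-z,0)$. Then (4), Lemma 5(ii), and Lemmas 8 and 10 give

$$(1-\lambda\eta z_-)\Big(\frac56-\frac54z\Big)\le(1-\lambda z)\min\Big\{R,\ R-\frac\theta2+\theta z\Big\}.\tag{10}$$

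**Case $\frac14\le s\le\frac23$.** Take $\lambda=\frac32$ and divide (10) by $1-\frac32z>0$. If $z\ge0$, we get $\frac56\le R$. If $z=-u$ with $0<u\le1$, we get

$$\frac56\le R+\frac54\eta u-\frac\theta2-\theta u\le R+\Big(\frac38\beta^2-\frac32\theta\Big)u\le R,$$

because $\theta\ge\beta^2/4$. In both cases $R\ge\frac56$, contradicting Lemma 6(ii).

**Case $0<s\le\frac14$.** Take $\lambda=\frac53$. If $0\le z<\frac35$, then (10) and Lemma 6(iii) give

$$\frac56-\frac54z\le\Big(1-\frac53z\Big)(0.72+0.6z)=0.72-0.6z-z^2 .$$

This implies $z^2-0.65z+0.11\le0$, which is impossible since $0.65^2<0.44$.

If $z=-u$ with $0<u\le1$, then $\frac56+\frac54u\ge\frac{25}{32}\big(1+\frac53u\big)$. So (10) gives

$$\frac{25}{32}\Big(1-\frac u2\Big)\le R-\frac\theta2-\theta u .$$

Both sides are affine in $u$. By Lemma 6(iii), the inequality fails at $u=0$, since $\frac{25}{32}>0.72$. It also fails at $u=1$, since $\frac{25}{64}>0.385$. Hence it fails on all of $[0,1]$.

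This proves Theorem 1. ∎

## 6. Proof of Corollary 2

**(a)** We use the following facts from [CRS], together with the higher regularity in [BFV, FV].

- A minimizer is smooth near every boundary point at which a blow-up is a half-space.
- Suppose all nontrivial minimizing cones in $\mathbb R^j$ are half-spaces. Then all nontrivial minimizing cones in $\mathbb R^{j+1}$ are regular. Moreover, singular sets of minimizers in $\mathbb R^n$ are empty for $n\le j$, and have dimension at most $n-j-1$ for $n>j$.

By [SV1], the hypothesis of the second fact holds for $j=2$. So minimizing cones in $\mathbb R^3$ are regular and stable, and Theorem 1 gives the hypothesis for $j=3$. If $s\le\frac23$, the same argument then gives it for $j=4$.

**(b)** Figalli and Valdinoci [FV] proved that entire $s$-minimal graphs over $\mathbb R^N$ are affine whenever there are no singular minimizing cones in $\mathbb R^N$. Apply (a).

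**(c)** By [CCS2, Theorem 1.8], the conclusion holds whenever all regular stable $s$-minimal cones in $\mathbb R^j$, $3\le j\le N$, are half-spaces. This is Theorem 1.

**(d)** The limits of $u$ as $x_{N+1}\to\pm\infty$ are stable solutions in $\mathbb R^N$. By (c), they are one-dimensional, possibly equal to $\pm1$. This implies that $u$ is a minimizer [CCS2, §1.4].

Every blow-down sequence of $u$ then has a subsequence converging to $\chi_E-\chi_{E^c}$, where $E\subset\mathbb R^{N+1}$ is a nontrivial minimizing cone. The level sets converge locally uniformly to $\partial E$ [CCS2, SV2].

By the proof of (a), $E$ is regular. By monotonicity, $e_{N+1}\cdot\nu$ has one sign, and Lemma 3 gives $\int_Mc\;e_{N+1}\cdot\nu=0$. By (2), either $E$ is a half-space or $e_{N+1}\cdot\nu\equiv0$. In the second case $E$ is invariant under translations along $e_{N+1}$. Its boundary is then smooth at the vertex as well, so $E$ is again a half-space.

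Thus the level sets of $u$ are asymptotically flat: in the ball of radius $r$ they lie in a slab of width $o(r)$ that separates the two phases. Dipierro, Serra and Valdinoci [DSV] proved that entire solutions with this property are one-dimensional. ∎
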